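\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[body={15cm,21.5cm},centering]{geometry}
\newtheorem{lem}{Lemma}[section]
\newtheorem{theor}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{rems}[lem]{Remarks}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Hh}{\mathbb H}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Qc}{\mathcal Q}
\newcommand{\e}{\varepsilon}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\step}[2]{\medskip\noindent{\bf Step~#1:} #2\\}

\title[Fourier's law for the Gaspard-Gilbert model]{A duality method for heat conduction:\\ Fourier's law and fluctuations\\ for the Gaspard-Gilbert model}
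\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We derive the nonlinear heat equation, with conductivity proportional to the square root of the temperature, from the one-dimensional Gaspard-Gilbert process of energy exchanges. This process is not of gradient type, and its jump rates are both degenerate and unbounded. The proof adapts the dual hierarchical method of Bresch, Duerinckx, and Jabin from mean-field limits to a hydrodynamic limit, and combines it with a large-scale regularity estimate for equilibrium correctors. It applies on arbitrary finite time intervals and to a general class of energy exchange models. The same analysis yields the Gaussian fluctuations around the heat equation, out of equilibrium.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{General overview}
We consider $N$ cells on the ring $\T_N:=\Z/N\Z$, carrying energies $z_x>0$. For the bond $(x,x+1)$, set $s_x:=z_x+z_{x+1}$ and $\alpha_x:=z_x/s_x$. Let $z^{x,\alpha'}$ be the configuration obtained by replacing $(z_x,z_{x+1})$ with $(\alpha's_x,(1-\alpha')s_x)$. We study the Markov process $z^N(t)$ generated by $N^2\sum_xL_x$, where
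\begin{equation}\label{eq:gen}
L_xG:=s_x^m\int_0^1\nabla_xG\;q(\alpha_x,d\alpha'),\qquad \nabla_xG(z,\alpha'):=G(z^{x,\alpha'})-G(z).
\end{equation}
Throughout, $0\le m<1$, $\gamma\ge1$, and $\pi$ is the Beta$(\gamma,\gamma)$ law. We assume that $\pi(d\alpha)q(\alpha,d\alpha')$ is symmetric and that
\begin{equation}\label{eq:ass}
\sup_\alpha q(\alpha,(0,1))<\infty,\qquad \Var_\pi(g)\le C\iint|g(\alpha')-g(\alpha)|^2q(\alpha,d\alpha')\pi(d\alpha)\quad\text{for all $g$}.
\end{equation}
Independent Gamma energies of shape $\gamma$ and scale $T$ then form a reversible state, the equilibrium at temperature $T$. The main example is the Gaspard-Gilbert model for a chain of locally confined hard spheres \cite{GG09,GKS},
\begin{equation}\label{eq:GG}
m=\tfrac12,\qquad\gamma=\tfrac32,\qquad q(\alpha,d\alpha')=c\,\Big(\frac{\min\{\alpha,1-\alpha,\alpha',1-\alpha'\}}{\alpha(1-\alpha)}\Big)^{\frac12}d\alpha'.
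\end{equation}
It satisfies \eqref{eq:ass}, since this density lies between $c\sqrt{\alpha'(1-\alpha')}$ and $c\sqrt2$.

The derivation of Fourier's law from mechanics is a central problem of statistical physics \cite{BLR}. Gaspard and Gilbert \cite{GG08,GG09} proposed to approach it in two steps, for particles that are trapped in chaotic billiard cells and rarely collide with their neighbors. The first step is a rare-collision limit, which should lead to a process of the form \eqref{eq:gen}. The second is the hydrodynamic limit of that process, which should lead to the heat equation
\begin{equation}\label{eq:heat}
\gamma\,\partial_t\Theta=\sigma\,\partial_u(\Theta^m\partial_u\Theta),\qquad u\in\T:=\R/\Z,
\end{equation}
with $m=\frac12$. To our knowledge, this second step has remained open. We carry it out here for initial data in local equilibrium, and we also identify the fluctuations around~\eqref{eq:heat}.

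\medskip
Three features of the model obstruct the usual methods. First, it is not of gradient type \cite{Sas16}, so that $\sigma$ is not a static average. Second, the current grows like the power $1+m$ of the energy. For $m>0$ it has no exponential moment, and the entropy inequality behind the methods of Varadhan \cite{Var} and Yau \cite{Yau} does not control it. Third, the rates vanish at low energy.

The rigorous theory of \eqref{eq:GG} has thus focused on equilibrium. Grigo, Khanin, and Sz\'asz \cite{GKS} bounded the spectral gap for rates that are bounded below. Sasada \cite{Sas15} obtained the sharp order of the gap for degenerate rates, including \eqref{eq:GG}. The variational formula for the conductivity was studied in \cite{Sas16,GG17}. Macroscopic equations were derived for special exchange rules of gradient type, such as the Kipnis-Marchioro-Presutti model \cite{KMP} and the stick process \cite{FIS}. For related non-gradient models of heat conduction, the results of \cite{OS,LOS} concern equilibrium fluctuations, hence the linearized heat equation. For non-gradient exclusion processes, where occupations are bounded and rates are uniformly positive, Funaki, Gu, and Wang \cite{FGW} proved the hydrodynamic limit with a small algebraic rate.

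\medskip
Fluctuations out of equilibrium are harder to reach. Apart from exactly solvable cases, they were obtained for the one-dimensional Ginzburg-Landau model \cite{CY} and, in dimensions $d\le3$, for weakly asymmetric exclusion \cite{JM} and for gradient exclusion with speed change \cite{LS}. All these models are of gradient type.

\subsection{Main result 1: Fourier's law}
Given a positive profile $T$ on $\T$, let $\nu_T$ be the law of independent Gamma energies of shape $\gamma$ and scales $T_x:=T(x/N)$. For constant $T$, we write $\E_T$ for the corresponding expectation, on $\T_N$ or on $\Z$. Let
\[j_x:=s_x(\alpha_x-\alpha')=\nabla_xz_{x+1}\]
be the energy transferred in a jump, and let $\tau_x$ denote translations. The conductivity is
\begin{equation}\label{eq:sigma}
\sigma:=\inf_F\ \frac12\,\E_1\Big[s_0^m\int_0^1\Big(j_0+\sum_{x\in\Z}\nabla_0\tau_xF\Big)^2q(\alpha_0,d\alpha')\Big],
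\end{equation}
where $F$ runs over square-integrable functions of finitely many energies. We shall see that $\sigma>0$. Fix a smooth $\Theta_\circ:\T\to(0,\infty)$, and let $\Theta$ be the global smooth positive solution of \eqref{eq:heat} with initial data $\Theta_\circ$.

Recall that a sequence of laws $\mu_N$ is \emph{contiguous} to another one $\mu'_N$ if $\mu'_N(A_N)\to0$ implies $\mu_N(A_N)\to0$.

\begin{theor}\label{th:main}
Assume that the law of $z^N(0)$ is contiguous to $\nu_{\Theta_\circ}$. Then, for all $t\ge0$, the law of $z^N(t)$ is contiguous to $\nu_{\Theta(t)}$. In particular, for all $\varphi\in C^1(\T)$,
\[\frac1N\sum_{x\in\T_N}\varphi(\tfrac xN)\,z^N_x(t)=\gamma\int_\T\varphi\,\Theta(t)+O_{\mathbb P}(N^{-\frac12}).\]
\end{theor}

\begin{rems}\
\begin{enumerate}[(a)]
\item \emph{Initial data:} The assumption holds for $\nu_{\Theta_\circ}$ itself, and whenever the relative entropy with respect to $\nu_{\Theta_\circ}$ is bounded. The rate $N^{-1/2}$ is optimal.
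\item \emph{Local equilibrium:} Contiguity transfers to $z^N(t)$ every law of large numbers that holds under $\nu_{\Theta(t)}$, including those for superlinear functions of the energies.
\item \emph{Scope:} The proof is one-dimensional. It does not address the first step of the Gaspard-Gilbert program, that is, the derivation of \eqref{eq:gen} from billiards.
\end{enumerate}
\end{rems}

\subsection{Main result 2: fluctuations around the heat equation}
Set $D:=\sigma\Theta^m/\gamma$ and $\chi:=\Theta^2/\gamma$, and consider the temperature fluctuation field
\[Y^N_t(\varphi):=\frac1{\sqrt N}\sum_{x\in\T_N}\varphi(\tfrac xN)\Big(\frac{z_x^N(t)}\gamma-\Theta(t,\tfrac xN)\Big).\]
Fluctuating hydrodynamics predicts $\partial_tY=\partial_u^2(DY)-\partial_u(\sqrt{2\chi D}\,\xi)$, with $\xi$ a space-time white noise. Let $P_{t,t'}$, $t\le t'$, be the backward propagator defined by $(\partial_t+D\partial_u^2)P_{t,t'}\varphi=0$ and $P_{t',t'}\varphi=\varphi$. The mild solution is
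\begin{equation}\label{eq:mild}
Y_{t'}(\varphi)=Y_0(P_{0,t'}\varphi)+\int_0^{t'}\!\!\int_\T\sqrt{2\chi D}\;\partial_uP_{t,t'}\varphi\;\xi(dt,du).
\end{equation}

\begin{theor}\label{th:fluct}
Let $z^N(0)$ have law $\nu_{\Theta_\circ}$. Then, for all $t_1,\ldots,t_k\ge0$ and $\varphi_1,\ldots,\varphi_k\in C^\infty(\T)$, the vector $(Y^N_{t_i}(\varphi_i))_i$ converges in law to $(Y_{t_i}(\varphi_i))_i$. Here $Y$ is given by \eqref{eq:mild}, and $Y_0$ is a white noise of variance $\chi|_{t=0}$, independent of $\xi$.
\end{theor}

We do not prove tightness of the trajectories.

\subsection{Dual hierarchical approach and correctors}
The strategy is taken from the work of Bresch, Duerinckx, and Jabin \cite{BDJ} on singular mean-field limits, in the form given to it by Duerinckx and Jabin \cite{DJ}. A bounded observable is evolved backward with the exact dynamics. It stays bounded, so its Hoeffding components with respect to the reference product law are controlled in $L^2$ at the fluctuation scale. A gain of spatial regularity gives a meaning to the singular term in their hierarchy. The limiting hierarchy is triangular, and its uniqueness yields the macroscopic limit and the fluctuations together. No exponential moment of the current enters this scheme, which is why it suits \eqref{eq:gen}.

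In our setting the singular term is a trace on the diagonal, and the regularity comes from a Dirichlet form. The new difficulty is that the hierarchy also contains diverging terms, as the model is not of gradient type. They are removed by a corrector, following Varadhan \cite{Var}, but this must now be done with precision $o(N^{-1/2})$ on each bond. A small algebraic rate of homogenization would not suffice. In Section~\ref{sec:corr}, we show that correctors of range $R$ achieve the precision $R^{-2.9}$. The proof uses the compactness method of Avellaneda and Lin \cite{AL}, in the blow-up form of Simon \cite{Sim}, with the diameter of a Hoeffding set in the role of the radial variable.

\section{Dual hierarchical method}

\subsection{Hoeffding chaos decomposition}
We call \emph{regular} a sequence of profiles $T=T^N(t,u)$ on $[0,t_*]\times\T$ that is bounded below by a positive constant and bounded in each $C^k$. Fix such a profile and take $N$ large. We write $\E$ and $\|\cdot\|$ for the expectation and the $L^2$ norm under $\nu_{T(t)}$. The symbol $\lesssim$ hides constants independent of $N$ and $t$.

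Any $\Psi\in L^2$ has an orthogonal Hoeffding decomposition $\Psi=\sum_{A\subset\T_N}\Psi_A$, where $\Psi_A$ depends on $(z_x)_{x\in A}$ and is centered in each of these variables. Set
\[\omega_x:=\frac{z_x-\gamma T_x}{T_x^2}=\partial_{T_x}\log\nu_T,\qquad\chi_x:=\frac{T_x^2}\gamma=\|\omega_x\|^{-2},\]
and let $\omega_A,\chi_A$ be the products over $x\in A$. The \emph{dual correlations} are
\begin{equation}\label{eq:bessel}
\hat\Psi(A):=\E[\Psi\omega_A],\qquad\text{so that}\quad\sum_A\chi_A|\hat\Psi(A)|^2\le\|\Psi\|^2.
\end{equation}

\subsection{Dual reformulation}
Set $b(u):=N(T(u)^{-1}-T(u+\frac1N)^{-1})$ and $b_x:=b(x/N)$. A jump on the bond $(x,x+1)$ multiplies the density of $\nu_T$ with respect to equilibrium by $e^{b_xj_x/N}$. Hence the measure
\[M_x(dz,d\alpha'):=\tfrac14(1+e^{b_xj_x/N})\,s_x^m\,q(\alpha_x,d\alpha')\,\nu_T(dz)\]
is invariant under the reversal $(z,\alpha')\mapsto(z^{x,\alpha'},\alpha_x)$. A \emph{flux} on this bond is a function of $(z,\alpha')$ that is odd under reversal. Functions of $(z,\alpha')$ are always measured in $L^2(M_x)$. Let
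\[\Dc(\Psi):=N^2\sum_x\|\nabla_x\Psi\|^2,\qquad\|\Psi\|_{H^1}^2:=\|\Psi\|^2+\Dc(\Psi).\]
On a given bond, write $G':=G(z^{x,\alpha'})$ and $\bar G:=\frac12(G+G')$. Finally, set
\[W:=\partial_t\log\nu_T=\sum_x\partial_tT_x\,\omega_x,\qquad w_x:=2N\tanh\frac{b_xj_x}{2N}.\]
Note that $\|W\|_{H^1}\lesssim N^{1/2}$, $|w_x|\lesssim s_x$, and $|w_x-b_xj_x|\lesssim s_x^2/N$.

A \emph{bounded dual solution} is a function $\Phi(t,z)$ on $[0,t_*]$ given by the expectation of $\Phi(t_*,z^N(t_*))$ for the process started from $z$ at time $t$, for some final data with $|\Phi(t_*)|\le1$. Then $|\Phi|\le1$. Since the rates are bounded on each energy shell, $\partial_t\Phi+N^2\sum_xL_x\Phi=0$ holds pointwise.

\begin{lem}[Dual reformulation]\label{lem:dual}
For a bounded dual solution $\Phi$ and a time-dependent $G$ for which the terms below are integrable,
\begin{equation}\label{eq:dual}
\frac d{dt}\E[\Phi G]=\E[\Phi(\partial_tG+WG)]+N\sum_x\int\nabla_x\Phi\,\big(N\nabla_xG+w_x\bar G\big)\,dM_x.
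\end{equation}
If $\Phi$ is real and $G\ge\frac12$, then $\frac d{dt}\E[\Phi^2G]$ is at least $\Dc(\Phi)$ plus the right-hand side of \eqref{eq:dual} evaluated at $\Phi^2$.
\end{lem}

\begin{proof}
Symmetrizing under reversal gives $-\E[GL_x\Psi]=\int\nabla_x\Psi(\nabla_xG+N^{-1}w_x\bar G)dM_x$, hence \eqref{eq:dual}. Moreover, $(\partial_t+N^2\sum_xL_x)\Phi^2=N^2\sum_xs_x^m\int|\nabla_x\Phi|^2q(\alpha_x,d\alpha')$ is nonnegative, with expectation $2\Dc(\Phi)$.
\end{proof}

\subsection{A priori estimates}
We use the following spectral gap estimate of Sasada \cite{Sas15}. At equilibrium, for an interval $I$ of $n\ge2$ sites with total energy $H_I$, and for any function $g$ of these sites,
\begin{equation}\label{eq:gap}
\Big(\frac{H_I}n\Big)^m\Var_1(g\,|\,H_I)\le Cn^2\sum_{x,x+1\in I}\E_1\Big[s_x^m\int|\nabla_xg|^2q(\alpha_x,d\alpha')\,\Big|\,H_I\Big],
\end{equation}
with $C$ independent of $n$ and $H_I$. This is proved there for $q(\alpha,\cdot)=\pi$ and all $m\ge0$, $\gamma>0$. The general case follows from \eqref{eq:ass}.

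Despite the degeneracy of the rates, $\Dc$ controls the gradients of dual correlations.

\begin{lem}\label{lem:apriori}
For any function $g$ of $(z_x,z_{x+1})$,
\begin{equation}\label{eq:slow}
|\E[g(\omega_{x+1}-\omega_x)]|^2\lesssim\|\nabla_xg\|^2+N^{-2}\Var(g).
\end{equation}
Consequently, summing over the sets $B$ of $n-1$ sites off the bond,
\begin{equation}\label{eq:grad}
\sum_x\sum_B\chi_B|\hat\Psi(B\cup\{x+1\})-\hat\Psi(B\cup\{x\})|^2\lesssim nN^{-2}\|\Psi\|_{H^1}^2.
\end{equation}
If $\T_N$ is split into consecutive arcs $I_i$ of about $\e N$ sites, $\e\le\frac14$, and if $\hat\Psi_i$ is the average of $\hat\Psi(x,y)$ over $I_i\times I_{i+1}$, then
\begin{equation}\label{eq:trace}
\sum_i\sum_{x\in I_i}|\hat\Psi(x,x+1)-\hat\Psi_i|\lesssim\e^{\frac12}\|\Psi\|_{H^1},\qquad\sum_x|\hat\Psi(x,x+1)|\lesssim\|\Psi\|_{H^1}.
\end{equation}
\end{lem}

\begin{proof}
Let $y:=\omega_{x+1}-\omega_x$, so that $\E y=0$ and $y=T_x^{-2}s_x(1-2\alpha_x)+O((1+s_x)/N)$. Given $s_x$, the law of $\alpha_x$ is $\pi$ tilted by $e^{-b_xs_x\alpha_x/N}$. Thus $|\E[y|s_x]|\lesssim(1+s_x^2)/N$, and its covariance with $g$ gives the last term in \eqref{eq:slow}. By \eqref{eq:ass},
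\[|\operatorname{Cov}(g,y|s_x)|\lesssim s_x^{1-\frac m2}e^{Cs_x/N}\,\E\Big[s_x^m\int|\nabla_xg|^2q(\alpha_x,d\alpha')\Big|s_x\Big]^{\frac12},\]
and \eqref{eq:slow} follows. For \eqref{eq:grad}, apply it to $g=\E[\Psi\omega_B|z_x,z_{x+1}]$ and use Bessel's inequality. Each component $\Psi_A$ enters $O(n)$ of the variances.

Finally, moving first the right point across $I_{i+1}$ and then the left point across $I_i$, we bound $\sum_{x\in I_i}|\hat\Psi(x,x+1)-\hat\Psi_i|^2$ by $C\e N$ times the sum of the squared gradients of $\hat\Psi$ on pairs in $I_i\cup I_{i+1}$. With \eqref{eq:grad}, this gives the first estimate in \eqref{eq:trace}. The second follows by fixing $\e$ and using \eqref{eq:bessel}.
\end{proof}

\section{Equilibrium case: correctors via large-scale regularity}\label{sec:corr}

In this section the chain is $\Z$ and, unless stated otherwise, the temperature is $1$. We drop the index of the bond $(0,1)$ and denote by $\Hh$ the Hilbert space of square-integrable fluxes on it. We fix
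\[\beta:=2.9.\]

We shall use the Laguerre polynomials, defined by $\sum_n\Lambda_n^a(z)w^n=(1-w)^{-a}e^{-zw/(1-w)}$. This generating function is the density of the Gamma law of shape $a$ and scale $1-w$ with respect to that of scale $1$. The $\Lambda_n^a$ are orthogonal under the latter, and
\begin{equation}\label{eq:lag}
\|\Lambda_{n+1}^a\|^2=\frac{a+n}{n+1}\|\Lambda_n^a\|^2,\qquad\Lambda_n^{2\gamma}(z_0+z_1)=\sum_{i=0}^n\Lambda_i^\gamma(z_0)\Lambda_{n-i}^\gamma(z_1).
\end{equation}

\subsection{Potentials and their gradients}
The next lemma replaces uniform ellipticity: the degenerate and unbounded weight $s^m$ does not appear in its norms of functions.

\begin{lem}\label{lem:two}
Let $g\in L^2$ be a function of $(z_0,z_1)$, with nonconstant Hoeffding components $g_0,g_1,g_{01}$. Let $g_0^\perp$ be the part of $g_0$ orthogonal to $\omega_0$. Then, viewing $g_0-g_1$ as a function of one energy,
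\begin{align}
\|g_0-g_1\|&\lesssim\|\nabla g\|,\label{eq:A}\\
\|\nabla g_0\|&\lesssim\|\nabla g\|+\|g\|,\label{eq:B}\\
\|g_0^\perp\|&\lesssim\|\nabla g\|+\|g_{01}\|.\label{eq:C}
\end{align}
The same holds with the two sites exchanged, and for Hilbert-valued $g$.
\end{lem}

\begin{proof}
Write $g=G(s)+\tilde g$ with $G:=\E[g|s]$. By \eqref{eq:ass}, $\E[s^m\tilde g^2]\lesssim\|\nabla g\|^2$. As $s\ge z_1$ and $m<\gamma$, the Cauchy-Schwarz inequality in $z_1$ gives, for any fixed polynomial $P$,
\begin{equation}\label{eq:CS}
\|\E[\tilde gP(z_1)|z_0]\|^2\le\E[z_1^{-m}P(z_1)^2]\,\E[s^m\tilde g^2]\lesssim\|\nabla g\|^2.
\end{equation}
Since $G(s)$ is symmetric in the two sites, \eqref{eq:A} follows with $P=1$.

By \eqref{eq:lag}, the coefficient of $\Lambda_n^\gamma(z_0)$ in $G(s)$ equals that of $\Lambda_{n-1}^\gamma(z_0)\Lambda^\gamma_1(z_1)$. These two polynomials have comparable norms, uniformly in $n$. For $n\ge2$, the first ones span the functions of the form $g_0^\perp$, and the second ones are centered in both variables. Using \eqref{eq:CS} with $P=1$ and $P=\Lambda_1^\gamma$, we get \eqref{eq:C}.

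For \eqref{eq:B}, note that $\|\nabla g_0\|^2\lesssim\E[(1+z_0^m)g_0^2]$. By Jensen's inequality, $\E[z_0^m\E[\tilde g|z_0]^2]\le\E[s^m\tilde g^2]$. It remains to show that $G\mapsto1_{z_0\ge1}z_0^{m/2}\E[G(s)|z_0]$ is bounded on $L^2$. After conjugation by the square roots of the Gamma densities, its kernel is a multiple of
\[1_{s>z\ge1}\,z^{\frac{m+\gamma-1}2}s^{-\frac{2\gamma-1}2}(s-z)^{\gamma-1}e^{-\frac{s-z}2}\le1_{s>z}(s-z)^{\gamma-1}e^{-\frac{s-z}2},\]
so Young's inequality applies. The Hilbert-valued case follows coordinatewise.
\end{proof}

A \emph{potential} is a translation-covariant family $f=(f_A)$, indexed by the finite nonempty sets $A\subset\Z$, where $f_A\in L^2$ depends on $(z_x)_{x\in A}$ and is centered in each variable. It represents the formal sum $\sum_Af_A$. A local function $F$ defines the potential $\Gamma_F:=\sum_x\tau_x(F-\E F)$. Conversely, a potential of finite range equals $\Gamma_F$ with $F=\sum_{\min A=0}f_A$.

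The Hoeffding decomposition in the variables off the bond splits any flux orthogonally as $J=\sum_BJ_B$, over the finite sets $B\subset\Z\setminus\{0,1\}$. We set $d(B):=\diam(B\cup\{0,1\})$ and
\begin{gather*}
(\nabla f)_B:=\nabla\big(f_{B\cup\{0\}}+f_{B\cup\{1\}}+f_{B\cup\{0,1\}}\big),\\
\Ec(f;r):=\sum_{d(B)\le r}\|(\nabla f)_B\|^2,\qquad\|f\|_r^2:=\sum_{\min A=0,\ \diam A\le r}\|f_A\|^2.
\end{gather*}
Let $\Pc_R$ be the space of potentials with $\nabla f\in\Hh$ and $f_A=0$ for $\diam A>R$. Let $\Gc$ be the closure in $\Hh$ of $\bigcup_R\nabla\Pc_R$, and let $J_*$ be the projection of $j$ onto $\Gc^\perp$. Then $\sigma=\|J_*\|^2=\langle J_*,j\rangle$. Applying \eqref{eq:A} to $z_1+f_{\{0\}}+f_{\{1\}}+f_{\{0,1\}}$ shows that $\sigma>0$.

We call $\sharp A$ the degree of $f_A$, and set $\hat f(A):=\E[f_A\omega_A]$. The projection of $f_A$ onto $\omega_A$ is its \emph{slow part}, and the rest is its \emph{fast part}. Listing the points of each set in increasing order identifies all components of a given degree with elements of one Hilbert space. We may thus define $\delta f(B):=f_{B\cup\{1\}}-f_{B\cup\{0\}}$, and \eqref{eq:A} reads
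\begin{equation}\label{eq:delta}
\|\delta f(B)\|\lesssim\|(\nabla f)_B\|.
\end{equation}
The slow part of degree one is a multiple of the total energy and has no gradient. After removing it, we have
\begin{equation}\label{eq:poinc}
\|f\|_R\lesssim R\|\nabla f\|\qquad\text{for }f\in\Pc_R.
\end{equation}
Indeed, in degrees $\ge2$, we move the rightmost point outward until the diameter exceeds $R$, and use \eqref{eq:delta}. In degree one, we use \eqref{eq:C}. In particular, $\nabla\Pc_R$ is closed.

\begin{lem}\label{lem:cut}
Let $f$ be a potential and $r\ge1$ an integer.
\begin{enumerate}[(i)]
\item There is a potential $f^\circ$ with $(\nabla f^\circ)_B=(\nabla f)_B$ for $d(B)\le4r$ and $\|f^\circ\|_r^2\lesssim r^2\Ec(f;4r)$.
\item Let $\zeta_r(d):=1\wedge(2-d/r)_+$ act on potentials by multiplication by $\zeta_r(\diam A)$, and on fluxes by multiplication by $\zeta_r(d(B))$. Then $\nabla(\zeta_rf)-\zeta_r\nabla f$ is supported in $d(B)\le2r$, and its norm is $\lesssim r^{-1}(\Ec(f;2r)^{1/2}+\|f\|_{2r})$.
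\item There is $\tilde f\in\Pc_{2r}$ with $(\nabla\tilde f)_B=(\nabla f)_B$ for $d(B)\le r$ and $\|\nabla\tilde f\|^2\lesssim\Ec(f;8r)$, provided the latter is finite.
\end{enumerate}
\end{lem}

\begin{proof}
Let $I:=[0,2r]$, $I':=[0,4r]$, $g:=\sum_{A\subset I'}f_A$, and $G:=\E[g|H_{I'}]$. As $G$ is a symmetric function, its Hoeffding components extend covariantly to all sets of diameter $\le4r$. The resulting potential has zero gradient for $d(B)\le4r$, since $\nabla_xG=0$ inside $I'$. Subtracting it from $f$ defines $f^\circ$. Each set of diameter $\le r$ has at least $r$ translates in $I$. Since $H_{I'}\ge H_{I'\setminus I}$, the conditional expectation of $(H_{I'}/r)^{-m}$ given $z_I$ is bounded. Hence, by \eqref{eq:gap},
\[r\|f^\circ\|_r^2\le\|\E[g-G|z_I]\|^2\lesssim\E\big[(H_{I'}/r)^m(g-G)^2\big]\lesssim r^3\Ec(f;4r).\]
This proves (i).

For (ii), the sets $B\cup\{0\}$, $B\cup\{1\}$, $B\cup\{0,1\}$ all have diameter $d(B)$ unless $B$ lies on one side of the bond. The empty set does not contribute. If $B\neq\varnothing$ lies on the left, say, the discrepancy is $O(1/r)\nabla f_{B\cup\{0\}}$, which we bound by \eqref{eq:B}. Each translation class of sets arises from $O(1)$ such $B$. For (iii), take $\tilde f:=\zeta_rf^\circ$, with $f^\circ$ given by (i) at scale $2r$.
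\end{proof}

\subsection{Large-scale regularity}
The following is the main estimate of this section.

\begin{prop}\label{prop:reg}
If $\nabla f\in\Hh$ is orthogonal to $\nabla\Pc_R$, then $\Ec(f;1)\lesssim R^{-2\beta}\|\nabla f\|^2$.
\end{prop}

\begin{proof}
It suffices to find $M_0$ such that, for all $r\ge M_0$ and all $\nabla f\perp\nabla\Pc_{M_0r}$,
\[\Ec(f;r)\le\tfrac12\max_{1\le M\le M_0}M^{-2\beta}\Ec(f;Mr).\]
Indeed, the maximum of $r^{-2\beta}\Ec(f;r)$ over $M_0\le r\le R$, if positive, is then attained at some $r>R/M_0$. Suppose that there is no such $M_0$. Then there are $r\uparrow\infty$ and potentials $f=f^r$ such that, for each fixed $M$ and all large $r$,
\begin{equation}\label{eq:blow}
\Ec(f;r)=1,\qquad\Ec(f;Mr)\le2M^{2\beta},\qquad\nabla f\perp\nabla\Pc_{Mr}.
\end{equation}
We reach a contradiction in four steps, passing freely to subsequences.

\step1{Compactness.}
Fix $M$, on which constants may now depend. Let $f^\circ$ be given by Lemma~\ref{lem:cut}(i) at scale $4Mr$. By \eqref{eq:delta},
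\begin{equation}\label{eq:H1}
\|f^\circ\|_{4Mr}^2+r^2\sum_{d(B)\le4Mr}\|\delta f^\circ(B)\|^2\lesssim r^2.
\end{equation}
We claim the following.
\begin{enumerate}[(a)]
\item The degrees larger than $k_0$ contribute $O(k_0^{-1/2}r^2)$ to $\|f^\circ\|_{Mr}^2$.
\item For fixed $k,n$, the sets of degree $k$ having two points within distance $n$ contribute $O(r)$ to $\|f^\circ\|_{2Mr}^2$.
\item For fixed $k$, the fast parts of degree $k$ contribute $O(r)$ to $\|f^\circ\|_{Mr}^2$.
\item For fixed $k\ge2$, the function $r^{(k-3)/2}\hat f^\circ(\lfloor r\,\cdot\rfloor)$ converges in $L^2$, on the $k$-tuples of diameter $<M$ modulo translations, to a symmetric $H^1$ function $\bar f_k$.
\end{enumerate}

For (a), let $v(A):=\sum_{i<i'}(x_i-x_{i'})^2$ for $A=\{x_1,\ldots,x_k\}$. The increments of $v$ over all $2k$ unit moves of one point sum to $2k(k-1)$. The two forbidden moves associated with a pair of adjacent points contribute $-2$ together. Hence the sum over allowed moves is at least $2k(k-1)$. Also, $|\delta v(B)|\le2k\,d(B)$. Summing by parts against $p(A):=\zeta_{Mr}(\diam A)\|f_A^\circ\|^2$, over the translation classes of degree $k$, we get
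\[2k(k-1)\sum_Ap(A)\le\sum_B|\delta v(B)||\delta p(B)|\lesssim k^{\frac32}r\,a_ka_k'+k\,a_k^2.\]
Here $a_k^2$ and $r^2a_k'^2$ are the contributions of degree $k$ to the two terms in \eqref{eq:H1}. We have used that each set has at most $2k$ moves, of which at most four change its diameter. Dividing by $k^2$ and summing over $k>k_0$ gives (a).

For (b), open the short gap by shifting all the points on its right by $0,1,\ldots,r$ sites. Each shift by one site consists of at most $k$ moves. The inequality $|p_0|^2\lesssim r^{-1}\sum_{i\le r}|p_i|^2+r\sum_{i<r}|p_{i+1}-p_i|^2$ and \eqref{eq:H1} then give the claim.

For (c), it suffices to bound, for each $x\in A$, the part of $f_A^\circ$ that is orthogonal to $\omega_x$ in the variable $z_x$. If $x+1\in A$, use (b). Otherwise use \eqref{eq:C} on the bond $(x,x+1)$, and then (b) for $A\cup\{x+1\}$.

For (d), map $x_1<\ldots<x_k$ to the nondecreasing tuple $(x_i-i)_i$, and extend $\hat f^\circ$ symmetrically to $\Z^k$. Each edge of $\Z^k$ then corresponds to an allowed move, so \eqref{eq:H1} and Rellich's theorem apply.

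Since $\delta f^\circ=\delta f$ on the sets considered, the limits for different $M$ differ by constants. We thus obtain a symmetric $\bar f_k\in H^1_{\rm loc}(\R^k)$, invariant under diagonal translations. By \eqref{eq:delta} and \eqref{eq:blow}, integrating modulo these translations,
\begin{equation}\label{eq:growth}
\int_{\diam\le M}|\nabla\bar f_k|^2\le C_kM^{2\beta}\qquad\text{for all }M\ge1.
\end{equation}

\step2{Homogenization: proof that, for $k\ge2$ and $\varphi\in C_c^\infty(\R^{k-1})$,}
\begin{equation}\label{eq:hom}
r^{\frac{1-k}2}\sum_y\varphi(\tfrac yr)\langle\nabla f,j\,\omega_y\rangle\to\sigma\lambda,\qquad\lambda:=\frac1\gamma\int_{\R^{k-1}}\varphi(y)\,\partial_1\bar f_k(0,y)\,dy,
\end{equation}
where $y$ runs over the $(k-1)$-tuples of distinct sites off the bond.

By Bessel's inequality and an $L^2$ approximation, we may assume that $0,y_1,\ldots,y_{k-1}$ are distinct on the support of $\varphi$. Fix $M$ large with respect to this support. Writing $\E^y$ for integration in the variables $z_y$, set
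\[U_B^r:=r^{\frac{1-k}2}\sum_y\varphi(\tfrac yr)\,\E^y[(\nabla f)_{B\cup y}\,\omega_y].\]
By the Cauchy-Schwarz inequality, $\limsup_r\sum_{d(B)\le n}\|U_B^r\|^2\le C$ with $C$ independent of $n$. Hence $U_B^r\rightharpoonup U_B$ for all $B$, for some $U\in\Hh$. We show that $U\perp\Gc$ and $U-\lambda j\in\Gc$. This implies $U=\lambda J_*$, hence $\langle U,j\rangle=\sigma\lambda$, which is \eqref{eq:hom}.

Given $p\in\Pc_n$, test the orthogonality in \eqref{eq:blow} with the potential
\[r^{\frac{1-k}2}\sum_A\sum_y\varphi\big(\tfrac{y-\min A}r\big)\,p_A\,\omega_y.\]
The terms of its gradient in which the bond meets $A$ give $r^{(1-k)/2}\sum_y\varphi(y/r)\,\omega_y\nabla p$, up to an error of norm $O(1/r)$ by \eqref{eq:B}. Those in which it meets $y$ involve differences of $\varphi$, since $\nabla(\omega_0+\omega_1)=0$, and have total norm $O(1/r)$. In the limit, $\langle U,\nabla p\rangle=0$.

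Next, for $\diam A\le n$, define a potential by
\[p_A^r:=r^{\frac{1-k}2}\sum_y\varphi\big(\tfrac{y-\min A}r\big)\,\E^y[f^\circ_{A\cup y}\,\omega_y].\]
For $d(B)\le n$, we have $(\nabla p^r)_B=U_B^r+\nabla\psi_B^r+o(1)$. Here $\psi_B^r=0$ if $B$ has a point on the left of the bond, and otherwise
\[\psi_B^r:=r^{\frac{1-k}2}\sum_y\big(\varphi(\tfrac{y-1}r)-\varphi(\tfrac yr)\big)\,\E^y[f^\circ_{B\cup\{1\}\cup y}\,\omega_y].\]
For $B\ne\varnothing$, \eqref{eq:B} and (b) give $\|\nabla\psi_B^r\|=O(r^{-1/2})$. For $B=\varnothing$, \eqref{eq:B} and \eqref{eq:H1} give $\|\nabla\psi_\varnothing^r\|\lesssim1$, while (c) and (d) give, in $L^2$,
\[\psi^r_\varnothing\to-\frac{\omega_1}\gamma\int\Big(\sum_i\partial_i\varphi\Big)(y)\,\bar f_k(0,y)\,dy=-\lambda\omega_1.\]
The last equality uses the translation invariance of $\bar f_k$. Thus $(\nabla p^r)_B\rightharpoonup(U-\lambda j)_B$, and $\limsup_r\Ec(p^r;n)\le C$ uniformly in $n$. By Lemma~\ref{lem:cut}(iii), there are uniformly bounded elements of $\Gc$ that agree with $U-\lambda j$ for $d(B)\le\lfloor n/8\rfloor$. Letting $n\uparrow\infty$, we obtain $U-\lambda j\in\Gc$.

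\step3{Proof that $\bar f_k$ is constant.}
For $x\in\Z^k$, with repetitions allowed, consider the Appell product
\[[x]:=\partial_{\mu_{x_1}}\!\cdots\partial_{\mu_{x_k}}\big|_{\mu=0}\prod_y\frac{e^{\mu_yz_y}}{\E[e^{\mu_yz_y}]}.\]
It is centered in each of its variables, and it equals $\omega_{x_1}\cdots\omega_{x_k}$ for distinct points. Its sum over all placements of some of the points in $\{0,1\}$, the others being off the bond, depends on $(z_0,z_1)$ only through $s$. In particular, the potential $I_k:=\sum_x[x]$ has zero gradient.

Let $\eta$ be smooth and symmetric on $\R^k$, invariant under diagonal translations, and compactly supported modulo them. The gradient of the potential $r^{(3-k)/2}\sum_x\eta(x/r)[x]$ involves only differences of $\eta$. It equals
\[k\,r^{\frac{1-k}2}\sum_y\partial_1\eta(0,\tfrac yr)\,j\,\omega_y+O(r^{-\frac12}),\]
because only $O(r^{k-2})$ terms have a repeated point or two points on the bond. By \eqref{eq:blow}, \eqref{eq:hom}, and symmetry, $\int\nabla\eta\cdot\nabla\bar f_k=0$. Hence $\bar f_k$ is harmonic on the hyperplane $\sum_ix_i=0$.

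For $k=2$, it is therefore affine. For $k\ge3$, \eqref{eq:growth} and the interior estimates bound its third derivatives by $CM^{\beta-2-(k-1)/2}$, which tends to $0$ as $\beta<3$. In all cases $\bar f_k$ is a symmetric polynomial of degree at most two on the hyperplane, hence of the form $c+c'|x|^2$. Harmonicity forces $c'=0$.

\step4{Conclusion.}
Take $M=2$ and fix $k_0$. The component of degree $k$ of $I_k$ is $k!\,\omega_A$, and its other components have lower degree and contribute $O(r^{k-2})$ to $\|I_k\|_{2r}^2$. Subtract from $f^\circ$ its slow part of degree one, and suitable multiples of $r^{(3-k)/2}I_k$ for $2\le k\le k_0$. By Steps~1 and~3, we can arrange that the resulting potential $p$ satisfies $\limsup_rr^{-2}\|p\|_{2r}^2\lesssim k_0^{-1/2}$. It has the same gradient as $f$ for $d(B)\le2r$. Since $\langle\nabla f,\nabla(\zeta_rp)\rangle=0$, Lemma~\ref{lem:cut}(ii) yields
\[1=\Ec(f;r)\le\langle\nabla f,\zeta_r\nabla p\rangle\lesssim r^{-1}(1+\|p\|_{2r}).\]
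This is impossible for large $k_0$ and $r$.
\end{proof}

\subsection{Local correctors}
We now construct correctors that remain accurate when the temperature varies slightly. We write $\|\cdot\|_{(T)}$, $\langle\cdot,\cdot\rangle_{(T)}$, and $\Gc_T$ for the objects at constant temperature $T$. For a flux $J$, let $\Div J:=s^m\int J\,q(\alpha_0,d\alpha')$, so that $\E_T[G\Div J]=-\langle\nabla G,J\rangle_{(T)}$.

The identity $\Div J=K-\tau_1K$ is preserved by the dilations
\[F^T(z):=TF(\tfrac zT),\qquad J^T(z,\alpha'):=TJ(\tfrac zT,\alpha'),\qquad K^T(z):=T^{1+m}K(\tfrac zT),\]
and $j^T=j$. If $T\le T'\le Te^{C/\ell}$, then on any $O(\ell)$ sites with total energy $H$,
\begin{equation}\label{eq:margin}
\frac{d\nu_T}{d\nu_{T'}}\lesssim\exp\Big(-\Big(\frac1T-\frac1{T'}\Big)H\Big).
\end{equation}
Thus, after lowering the temperature by a factor $e^{-c/\ell}$, multiplication by $H^k$ costs only $O(\ell^k)$ in $L^2$.

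\begin{prop}\label{prop:corr}
For every dyadic $R$, there are functions $F_\ell,K_\ell$ and fluxes $J_\ell$, $\ell=1,2,4,\ldots,R$, depending on the sites within distance $C\ell$ of the origin, with sums $F,K,J$, such that:
\begin{enumerate}[(i)]
\item $\Div J_\ell=K_\ell-\tau_1K_\ell$, and $\partial_T\E_T[F_\ell]=0$ at $T=1$.
\item At temperature $e^{1/\ell}$, we have $\|F_\ell\|\lesssim\ell^{1-\beta}$, $\|J_\ell\|\lesssim\ell^{-\beta}$, and $\|K_\ell\|\lesssim\ell^{3/2-\beta}$. The derivatives $\partial_TF_\ell^T$ and $\partial_TK_\ell^T$ at $T=1$ satisfy the same bounds as $F_\ell$ and $K_\ell$, multiplied by $R$.
\item At temperature $e^{1/R}$, we have $\|j+\nabla\Gamma_F-J\|\lesssim R^{-\beta}$.
\item The function $\varsigma(T):=T^{-m-2}\langle J,j\rangle_{(T)}$ equals $T^{-m}\partial_T\E_T[K]$. For $|\log T|\le1/R$, it satisfies $|\varsigma-\sigma|\lesssim R^{-\beta}$ and $|\varsigma'|+|\varsigma''|\lesssim R^{2-\beta}$.
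\end{enumerate}
\end{prop}

\begin{proof}
We split the proof into three steps.

\step1{Approximation at temperature $1$.}
Let $f^\ell$ minimize $\|j+\nabla f\|$ over $\Pc_\ell$, and set $p:=f^{2\ell}-f^\ell$. Then $\nabla p\perp\nabla\Pc_\ell$, and Proposition~\ref{prop:reg} gives
\[\|\nabla p\|^2=-\langle j+\nabla f^\ell,\nabla p\rangle=-\langle j,\nabla p\rangle\lesssim\Ec(p;1)^{\frac12}\lesssim\ell^{-\beta}\|\nabla p\|.\]
Summing over dyadic scales, $\|j+\nabla f^\ell-J_*\|\lesssim\ell^{-\beta}$.

The flux $j+\nabla f^\ell$ is supported in $d(B)\le\ell+1$. For any $p\in\bigcup_n\Pc_n$, let $\tilde p$ be given by Lemma~\ref{lem:cut}(iii) with $r=\ell+1$. Then
\[|\langle j+\nabla f^\ell,\nabla p\rangle|=|\langle j+\nabla f^\ell-J_*,\nabla\tilde p\rangle|\lesssim\ell^{-\beta}\Ec(p;8\ell+8)^{\frac12}.\]
By the Riesz theorem, we can therefore correct $j+\nabla f^\ell$ by a flux of norm $O(\ell^{-\beta})$, supported in $d(B)\le8\ell+8$, into a local flux $\tilde J_\ell\perp\Gc$.

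Testing this orthogonality with bounded local functions shows that the Hoeffding components of $\Div\tilde J_\ell\in L^1$, once translated to $\min A=0$, sum to zero in each translation class. Subtracting these translates and telescoping, we find $\Div\tilde J_\ell=\tilde K_\ell-\tau_1\tilde K_\ell$ for some $\tilde K_\ell$ of range $O(\ell)$.

\step2{Dyadic pieces.}
Dilate $f^\ell,\tilde J_\ell,\tilde K_\ell$ by $e^{4/\ell}$, keeping the same names. By \eqref{eq:margin}, for $|\log T|\le3/\ell$, we have $\|j+\nabla f^\ell-\tilde J_\ell\|_{(T)}\lesssim\ell^{-\beta}$. Moreover $\tilde J_\ell\perp\Gc_T$, because its divergence is square-integrable and telescopes. By scaling, $J_*^T$ is the projection of $j$ onto $\Gc_T^\perp$. Pythagoras' theorem then gives
\begin{equation}\label{eq:pyth}
\|j+\nabla f^\ell-J_*^T\|_{(T)}+\|\tilde J_\ell-J_*^T\|_{(T)}\lesssim\ell^{-\beta}.
\end{equation}
Set $J_\ell:=\tilde J_\ell-\tilde J_{\ell/2}$ and $K_\ell:=\tilde K_\ell-\tilde K_{\ell/2}$, where objects of index $\frac12$ are zero. At temperature $e^{3/\ell}$, \eqref{eq:pyth} gives $\|J_\ell\|\lesssim\ell^{-\beta}$. At the same temperature, \eqref{eq:pyth} and \eqref{eq:poinc} provide a local $F_\ell$ with $\nabla\Gamma_{F_\ell}=\nabla f^\ell-\nabla f^{\ell/2}$ and $\|F_\ell\|\lesssim\ell^{1-\beta}$.

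For a suitable $n=O(\ell)$, the sum $\sum_{0\le x<n}\tau_x\Div J_\ell=K_\ell-\tau_nK_\ell$ is a difference of independent variables. Hence, after centering, $\|K_\ell\|\lesssim\ell\|\Div J_\ell\|\lesssim\ell^{1+m/2-\beta}$ at temperature $e^{2/\ell}$.

\step3{Smoothing in the temperature.}
Replace all the pieces by the averages of their dilations by $e^{t/R}$, against a fixed smooth probability density with compact support in $0<t<1$. By \eqref{eq:margin}, the bounds in (ii) and (iii) hold. Derivatives in the dilation parameter fall on the density and cost a factor $R$.

The number $c_\ell:=\partial_T\E_T[F_\ell]|_{T=1}$ is the covariance of $F_\ell$ with the total energy of $O(\ell)$ sites, so $|c_\ell|\lesssim\ell^{3/2-\beta}$. Subtracting $c_\ell\ell^{-1}\sum_{x=1}^\ell(z_x/\gamma-1)$ from $F_\ell$ achieves (i). This changes neither $\nabla\Gamma_F$ nor the bounds.

Testing $\Div J=K-\tau_1K$ with $\sum_xxz_x$ gives $\langle J,j\rangle_{(T)}=T^2\partial_T\E_T[K]$. As $\langle J_*^T,j\rangle_{(T)}=\sigma T^{m+2}$, the bound on $\varsigma-\sigma$ follows from (iii) as in \eqref{eq:pyth}. Differentiating the Gamma densities gives $|\varsigma'''|\lesssim\sum_\ell\ell^{3-\beta}\lesssim R^{3-\beta}$. Interpolation on an interval of length of order $1/R$ completes the proof of (iv).
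\end{proof}

\section{Non-equilibrium case: hierarchical estimates via correctors}

We return to $\T_N$. For a regular profile, define
\begin{equation}\label{eq:kappa}
\kappa[T]:=\frac\sigma{\gamma^2}\Big(mT^{m+1}\partial_u^2T+(m^2+m+2)T^m(\partial_uT)^2\Big).
\end{equation}
The next result gives the regularity of dual correlations and the first equation of their hierarchy. The other equations will follow by varying the profile.

\begin{prop}\label{prop:key}
Let $T$ be a regular profile with $\gamma\partial_tT-\sigma\partial_u(T^m\partial_uT)=O(1/N)$. Then, uniformly over bounded dual solutions $\Phi$ and $t\in[0,t_*]$,
\begin{gather}
\int_0^{t_*}\Dc(\Phi)\lesssim1,\label{eq:energy}\\
\E_{\nu_{T(t)}}[\Phi(t)]=\E_{\nu_{T(t_*)}}[\Phi(t_*)]+\frac12\int_t^{t_*}\sum_x\kappa[T](\tfrac xN)\,\hat\Phi(x,x+1)+o(1).\label{eq:key}
\end{gather}
\end{prop}

Fix a dyadic $R$ of order $N^{1/5}$. For $\ell\le R$, we say that a function, or a flux on the bond $(x,x+1)$, has \emph{size $A$ at $(x,\ell)$} if it depends only on the sites within distance $C\ell$ of $x$ and has norm $O(A)$ at the constant temperature $T_xe^{c/\ell}$. Here $c,C>0$ are fixed constants, and $c$ may decrease from line to line.

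On such a window the profile varies by $O(\ell/N)\ll1/\ell$. As in \eqref{eq:margin}, size $A$ therefore implies norm $O(A)$ under $\nu_T$ or $M_x$. Likewise, if $H$ is the energy of the window, multiplication by $H^ke^{C\ell H/N}$ multiplies the size by $\ell^k$. We also use that functions $f_x$ of range $O(\ell)$ around $x$ satisfy
\begin{equation}\label{eq:sum}
\Big\|\sum_x(f_x-\E f_x)\Big\|^2\lesssim\ell\sum_x\|f_x\|^2.
\end{equation}

\subsection{Local observables}
We start with a static form of the second-order Boltzmann-Gibbs principle of Gon\c calves and Jara \cite{GJ}, adapted to local equilibrium.

\begin{lem}\label{lem:BG}
Let $f_x$ have size $1$ at $(x,\ell)$, and set $g_x(\theta):=\E_\theta[f_x]$ for constant temperatures $\theta$. Then $|g_x''(T_x)|\lesssim\ell$. Let $\E\Psi=0$, and assume either that $\hat\Psi(\{x\})=0$ for all $x$, or that $g_x'(T_x)=0$ for all $x$. Then
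\[\Big|\sum_x\E[\Psi f_x]-\frac12\sum_xg_x''(T_x)\chi_x^2\,\hat\Psi(x,x+1)\Big|\lesssim\ell^{\frac52}N^{-\frac12}\log N\,\|\Psi\|_{H^1}.\]
If $f_x=0$ outside an arc, then for any fixed $\delta>0$ only the bonds within distance $\delta N$ of that arc are needed in $\Dc(\Psi)$, with a constant depending on $\delta$.
\end{lem}

\begin{proof}
We split the proof into three steps.

\step1{Taylor expansion.}
Let $I$ be the window of $f_x$ and $\theta_0:=T_xe^{c/\ell}$. Expand $G:=\E_{\theta_0}[f_x|H_I]$ in the polynomials $\Lambda_n^a(H_I/\theta_0)$, with $a:=\gamma\sharp I$. Then
\[g_x(\theta)=\sum_n\E_{\theta_0}[G\Lambda_n^a]\,w^n,\qquad w:=1-\theta/\theta_0.\]
Give such a power series the $L^2(\nu_{\theta_0})$ norm of the corresponding $G$. By \eqref{eq:lag}, the shift $\mathcal S:g\mapsto(g(w)-g(0))/w$ has norm at most $\sqrt a$. The point $w_1:=1-T_x/\theta_0$ satisfies $w_1\sqrt a\le\frac12$ if $c$ is small. Hence evaluation at $w_1$ is bounded, and the operator
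\[g\mapsto\frac{g(w)-g(w_1)}{w-w_1}=\sum_{i\ge0}w_1^i\mathcal S^{i+1}g\]
has norm $O(\ell^{1/2})$. Applying it three times,
\[g_x(\theta)=c_0+c_1(\theta-T_x)+c_2(\theta-T_x)^2+(\theta-T_x)^3\,\E_\theta[G_3(H_I)],\]
where $|c_i|\lesssim\ell^{i/2}$ and $G_3$ has size $\ell^{3/2}$.

Take three more disjoint windows of $\ell$ sites next to $I$. Among the four windows, let the first be leftmost and the second rightmost. Let $\xi_i$ be the average of $z_y/\gamma-T_x$ on the $i$th one. It has size $\ell^{-1/2}$, and $\E_\theta\xi_i=\theta-T_x$. Hence
\[\rho_x:=f_x-c_0-c_1\xi_1-c_2\xi_1\xi_2-\xi_1\xi_2\xi_3G_3\]
has size $1$, and $\E_\theta\rho_x=0$ for all $\theta$ near $T_x$. Let $I_x$ be an interval of length $O(\ell)$ containing the four windows and $\ell$ further sites, with energy $H$. By uniqueness of Laplace transforms, $\rho_x$ has zero conditional mean given $H$ at equilibrium.

\step2{Contribution of $\rho_x$.}
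Given $H$, the law of $z_{I_x}$ under $\nu_T$ has density $e^{O(\ell H/N)}$ with respect to its equilibrium law. Therefore $\|\E[\rho_x|H]\|\lesssim\ell^2/N$. By \eqref{eq:sum}, these conditional means contribute $O(\ell^{5/2}N^{-1/2}\|\Psi\|)$. The same comparison and \eqref{eq:gap} give
\[|\E[\Psi(\rho_x-\E[\rho_x|H])]|\lesssim\ell\,\E\big[e^{C\ell H/N}(H/\ell)^{-m}\rho_x^2\big]^{\frac12}\Big(\sum_{y,y+1\in I_x}\|\nabla_y\Psi\|^2\Big)^{\frac12}.\]
The expectation on the right is bounded, since $H$ dominates the energy of $\ell$ sites that are independent of $\rho_x$. The sum over $x$ is $O(\ell^{3/2}N^{-1/2}\Dc(\Psi)^{1/2})$.

\step3{Contribution of the other terms.}
Replace each $\xi_i$ by $\xi_i'$, the average of $\chi_x\omega_y$ over the same window. Since $\|\xi_i-\xi_i'\|\lesssim\ell/N$, the resulting error is admissible by \eqref{eq:sum}. The constant and linear terms then vanish against $\Psi$ by assumption. In the quadratic term, the two points are brought to $(x,x+1)$ by $O(\ell)$ moves. By \eqref{eq:grad}, this costs $O(\ell^2N^{-1/2}\|\Psi\|_{H^1})$ in total.

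The last term is bounded by $C\sum_x\max|p_x|$, where
\[p_x(y,y'):=\E[\Psi\,\omega_y\omega_{y'}\,\xi_3'G_3].\]
Here we let $y$ and $y'$ range over $\delta N/2$ sites, with $\delta\le\frac1{10}$, on the left and on the right of the support of $\xi_3'G_3$, respectively. That function is centered and has norm $O(\ell)$. Split the indices $x$ into $O(\ell)$ families with disjoint windows. Within a family, the functions $\omega_y\omega_{y'}\xi_3'G_3$ are orthogonal, because their Hoeffding sets determine $(x,y,y')$. The same holds with $\omega_y$ or $\omega_{y'}$ removed. Thus Bessel's inequality and \eqref{eq:slow} give, for each family,
\[\sum_x\sum_{y,y'}\big(|\nabla p_x|^2+N^{-2}|p_x|^2\big)\lesssim\ell^2N^{-2}\|\Psi\|_{H^1}^2,\]
where $\nabla$ is the discrete gradient in $(y,y')$. Each $\Psi_A$ enters only $O(1)$ of the variances in \eqref{eq:slow}, as only extreme points are moved. By the discrete Sobolev inequality on a two-dimensional square of side of order $N$, $\max|p_x|^2$ is at most $C\log N$ times the inner sum. Altogether, $\sum_x\max|p_x|\lesssim\ell^{3/2}N^{-1/2}\log N\|\Psi\|_{H^1}$.
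\end{proof}

\subsection{Corrected local equilibrium}
Let $a=a^N(t,u)$ be bounded in each $C^k$, and set $a_x:=a(x/N)$. With $F,J$ from Proposition~\ref{prop:corr}, define
\[V[a]:=\frac1N\sum_xa_x\big(\tau_xF^{T_x}-\E[\tau_xF^{T_x}]\big),\qquad\mathcal J_x:=\tau_xJ^{T_x}.\]
Define the function $S[a]$ by requiring, for all $\Psi$,
\begin{equation}\label{eq:S}
\E[\Psi S[a]]=N\sum_xa_x\int\nabla_x\Psi\,\mathcal J_x\,dM_x.
\end{equation}

\begin{lem}\label{lem:V}
Under the assumptions of Proposition~\ref{prop:key}, the following holds for $V=V[a]$.
\begin{enumerate}[(i)]
\item $a_xj_x+N\nabla_xV=a_x\mathcal J_x+e_x$, with $\sup_x\|e_x\|=o(N^{-1/2})$.
\item If $a$ is supported in an arc of length $\delta\le1$, then
\[\|V\|+\sup_x\big\|(1+s_x)^2(|V|+|V'|)\big\|_{L^2(M_x)}\le C\|a\|_{L^\infty}(\delta/N)^{\frac12}+o(N^{-\frac12}).\]
\item $|\E[\Psi V]|\lesssim N^{-1}\|\Psi\|_{H^1}$, with the localization of Lemma~\ref{lem:BG}, and $\|\partial_tV\|=o(1)$.
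\item $\|S[a]\|\lesssim RN^{1/2}$, and
\[\E[\Psi(W+S[b])]=-\frac12\sum_x\kappa[T](\tfrac xN)\hat\Psi(x,x+1)+o(1)\|\Psi\|_{H^1}.\]
\end{enumerate}
\end{lem}

\begin{proof}
We split the proof into three steps.

\step1{Proof of (i)--(iii).}
We have
\[e_x=a_x\tau_x(j+\nabla\Gamma_F-J)^{T_x}+\sum_\ell\sum_y\nabla_x\tau_y\big(a_yF_\ell^{T_y}-a_xF_\ell^{T_x}\big).\]
For each $\ell$, the inner sum has $O(\ell)$ nonzero terms, each of size $\frac\ell NR\ell^{3/2-\beta}$. Hence $\|e_x\|\lesssim R^{-2.9}+R^{1.6}/N$, which proves (i).

The bound on $\|V\|$ follows from \eqref{eq:sum}, since $\sum_\ell\ell^{3/2-\beta}<\infty$. In the weighted bound, the terms that do not depend on the bond are estimated in the same way, by independence. The others contribute at most $CN^{-1}\sum_\ell\ell\cdot\ell^{5/2}\ell^{1-\beta}\lesssim R^{1.6}/N$. This proves (ii).

For (iii), apply Lemma~\ref{lem:BG} to $a_x\tau_xF_\ell^{T_x}$, for which $g_x'(T_x)=0$. With \eqref{eq:trace}, whose proof localizes in the same way,
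\[N|\E[\Psi V]|\lesssim\sum_\ell\ell^{1-\beta}\big(\ell+\ell^{\frac52}N^{-\frac12}\log N\big)\|\Psi\|_{H^1}\lesssim\|\Psi\|_{H^1}.\]
The centered part of $\partial_tV$ has norm $O(RN^{-1/2})$ by \eqref{eq:sum}. Its mean is $-\E[WV]=O(N^{-1/2})$.

\step2{Local form of $S[a]$.}
By reversal and summation by parts, $S[a]=\sum_\ell\sum_xS_{\ell,x}$, where
\[S_{\ell,x}:=-N\tau_x\big(a_xK_\ell^{T_x}-a_{x-1}K_\ell^{T_{x-1}}\big)-\frac N2a_xs_x^m\int\big(e^{b_xj_x/N}-1\big)\,\tau_xJ_\ell^{T_x}\,q(\alpha_x,d\alpha').\]
This function has size $R\ell^{3/2-\beta}$. As $\E S[a]=0$, \eqref{eq:sum} gives $\|S[a]\|\lesssim RN^{1/2}$.

Now take $a=b$ and $g_x(\theta):=\sum_\ell\E_\theta[S_{\ell,x}]$. By Proposition~\ref{prop:corr}(iv),
\[\partial_\theta\E_\theta[K^{T_x}]=\theta^m\varsigma(\theta/T_x),\qquad\langle J^{T_x},j\rangle_{(\theta)}=\theta^{m+2}\varsigma(\theta/T_x).\]
Replacing $N(e^{b_xj_x/N}-1)$ by $b_xj_x$ changes $g_x''(T_x)$ by $O(N^{-1}\sum_\ell\ell^{7/2-\beta})$. Since $\varsigma\to\sigma$ and $\varsigma',\varsigma''\to0$, we find, uniformly in $x$,
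\[g_x''(T_x)=-\sigma\big(mT^{m-1}\partial_ub+(m+1)(m+2)T^mb^2\big)(\tfrac xN)+o(1).\]
Inserting $b=T^{-2}\partial_uT+O(1/N)$, this becomes
\begin{equation}\label{eq:gpp}
\chi_x^2\,g_x''(T_x)=-\kappa[T](\tfrac xN)+o(1).
\end{equation}

\step3{Proof of the identity in (iv).}
Write $\Psi=\E\Psi+\Psi_1+\Psi_2$ with $\Psi_1:=\sum_x\chi_x\hat\Psi(x)\omega_x$. The constant does not contribute. We have $\nabla_x\Psi_1=\gamma^{-1}(\hat\Psi(x+1)-\hat\Psi(x))j_x$, so \eqref{eq:grad} gives $\|\Psi_1\|_{H^1}+\|\Psi_2\|_{H^1}\lesssim\|\Psi\|_{H^1}$.

Freezing the temperature at $T_x$ changes $\int j_x\mathcal J_x\,dM_x$ by $O(N^{-1}\sum_\ell\ell^{2-\beta})$. This integral therefore equals $\sigma T_x^{m+2}+o(N^{-1/2})$. By \eqref{eq:S}, \eqref{eq:grad}, and summation by parts,
\[\E[\Psi_1(W+S[b])]=\sum_x\hat\Psi(x)\Big(\partial_tT-\frac\sigma\gamma\partial_u(T^m\partial_uT)+O(\tfrac1N)\Big)(\tfrac xN)+o(1)\|\Psi\|_{H^1}.\]
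This is $o(1)\|\Psi\|_{H^1}$, by the equation for $T$ and \eqref{eq:bessel}.

Finally, $\E[\Psi_2W]=0$, and Lemma~\ref{lem:BG} applies to $\Psi_2$ and $S_{\ell,x}$. The errors sum to $O(R^{2.1}N^{-1/2}\log N)\|\Psi\|_{H^1}=o(1)\|\Psi\|_{H^1}$. We conclude by \eqref{eq:gpp} and \eqref{eq:trace}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:key}}
We may assume that $\Phi$ is real. Let $V:=V[b]$. By Lemma~\ref{lem:V}(i) and (iv), for all $\Psi$,
\begin{multline}\label{eq:static}
\E[\Psi W]+N\sum_x\int\nabla_x\Psi\,(b_xj_x+N\nabla_xV)\,dM_x\\
=-\frac12\sum_x\kappa[T](\tfrac xN)\hat\Psi(x,x+1)+o(1)\|\Psi\|_{H^1},
\end{multline}
and the right-hand side is $O(\|\Psi\|_{H^1})$ by \eqref{eq:trace}. Since $1+V$ need not be positive, we first truncate it. We split the proof into four steps.

\step1{Truncation.}
Let $V^\flat:=(-\frac12)\vee(V\wedge\frac12)$ and $V^\sharp:=V-V^\flat$. We show that $\Dc(V^\sharp)\lesssim1$. We have $|\nabla_xV^\sharp|^2\le\nabla_xV^\sharp\nabla_xV$. Moreover, $1\le2(|V|+|V'|)$ wherever $\nabla_xV^\sharp\ne0$. Taking $\Psi=V^\sharp$ in \eqref{eq:static} and using Lemma~\ref{lem:V}(ii), we get
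\[\Dc(V^\sharp)\lesssim\|V\|\|W\|+\|V^\sharp\|_{H^1}+N\sum_x\|\nabla_xV^\sharp\|\,\|s_x(|V|+|V'|)\|\lesssim1+\Dc(V^\sharp)^{\frac12},\]
and the claim follows.

\step2{Proof of \eqref{eq:energy}.}
Apply the second part of Lemma~\ref{lem:dual} with $G:=1+V^\flat\in[\frac12,\frac32]$. We decompose
\[N\nabla_xG+w_x\bar G=(b_xj_x+N\nabla_xV)-N\nabla_xV^\sharp+(w_x-b_xj_x)+w_x\overline{V^\flat}.\]
The first term, together with $\E[\Phi^2W]$, is controlled by \eqref{eq:static}. The squared norms of the other three have a bounded sum over $x$, by Step~1 and Lemma~\ref{lem:V}(ii). In addition, $\E[|\partial_tV^\flat|+|WV^\flat|]\lesssim1$. As $|\Phi|\le1$, we have $\Dc(\Phi^2)\le4\Dc(\Phi)$. Thus
\[\Dc(\Phi)\le\frac d{dt}\E[\Phi^2G]+C\big(1+\Dc(\Phi)^{\frac12}\big),\]
and \eqref{eq:energy} follows by integration in time.

\step3{First-order correction.}
Now apply \eqref{eq:dual} with $G=1+V$. By Bernstein's inequality, the event $|W|>N^{1/2}\log N$ has probability $O(N^{-k})$ for all $k$. Since $\nabla_x(\Phi W)=\bar W\nabla_x\Phi+\bar\Phi\nabla_xW$ and $\Phi$ is bounded, we deduce
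\[\|\Phi W\|_{H^1}\lesssim N^{\frac12}\log N\,\big(1+\Dc(\Phi)^{\frac12}\big).\]
By Lemma~\ref{lem:V}(iii) and \eqref{eq:energy}, both $\E[\Phi WV]$ and $\E[\Phi\partial_tV]$ tend to $0$ in $L^1(0,t_*)$. The same holds for the error made in replacing $w_x$ by $b_xj_x$. In view of \eqref{eq:static}, the identity \eqref{eq:key} is thus reduced to
\begin{equation}\label{eq:Q}
\int_t^{t_*}\Qc(b,b)\to0,\qquad\Qc(a,a'):=N\sum_xa_x\int\nabla_x\Phi\;j_x\,\overline{V[a']}\,dM_x.
\end{equation}

\step4{Second-order correction: proof of \eqref{eq:Q}.}
First let $a,a'$ be supported in fixed disjoint closed arcs. Then $V[a]$ and $V[a']$ depend on disjoint sets of sites. Apply \eqref{eq:dual} with $G=V[a]V[a']$. By independence and Lemma~\ref{lem:V}, $G$ has norm $O(1/N)$, also with the weights in (ii). The boundary terms, and the terms involving $\partial_tG$, $WG$, and $w_x\bar G$, therefore vanish in the limit. Using Lemma~\ref{lem:V}(i) for $N\nabla_xG$, and \eqref{eq:S} with $\Psi=\Phi V[a']$ and $\Psi=\Phi V[a]$, we obtain
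\[\int_t^{t_*}\big(\Qc(a,a')+\Qc(a',a)\big)=\int_t^{t_*}\E\big[\Phi\big(S[a]V[a']+S[a']V[a]\big)\big]+o(1).\]
Integrate $\Phi S[a]$ in the variables on which $S[a]$ depends. The $H^1$ norm of the result, localized near the support of $a'$, is at most $\|S[a]\|\|\Phi\|_{H^1}$. By Lemma~\ref{lem:V}(iii)--(iv), and by symmetry in $a,a'$, the integral on the right is $O(RN^{-1/2})$.

Now write $b=\sum_ia^i$ using a smooth partition of unity, with supports in arcs of length $\delta$, such that each arc is within distance $\delta$ of $O(1)$ others. By the above, the pairs of arcs at distance larger than $\delta$ contribute $o(1)$ to \eqref{eq:Q}. At each $x$, only $O(1)$ of the remaining pairs contribute. By Lemma~\ref{lem:V}(ii), their total contribution to $\Qc(b,b)$ is at most $(C\delta^{1/2}+o(1))\Dc(\Phi)^{1/2}$. We let $N\uparrow\infty$ and then $\delta\downarrow0$.\qed

\section{Limiting hierarchy and Fourier's law}

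We now take $\Theta$ as the reference profile and follow the scheme of \cite[Section~5]{DJ}. A direct computation from \eqref{eq:heat} and \eqref{eq:kappa} gives
\begin{equation}\label{eq:kappa2}
\kappa:=\kappa[\Theta]=\partial_u^2(\chi D)-\partial_t\chi.
\end{equation}
For bounded dual solutions $\Phi_N$, define the rescaled dual correlations on $\T^n$ by
\[C_{N,n}(t;u_1,\ldots,u_n):=N^{\frac n2}\hat\Phi_N\big(t;\{\lfloor Nu_1\rfloor,\ldots,\lfloor Nu_n\rfloor\}\big),\]
with value $0$ if two sites coincide. By \eqref{eq:bessel}, $\|C_{N,n}(t)\|_{L^2}^2\le C^nn!$. The singular term of the hierarchy is
\[\Tr_tg:=\frac12\int_\T\kappa(t,u)\,g(u,u,\cdot)\,du.\]
It is bounded from $H^1(\T^{n+2})$ to $L^2(\T^n)$, uniformly in $n$.

\subsection{Weak compactness}
For $h\in\mathbb C^{\T_N}$, viewed as a step function, set
\[U_N(t,h):=\int\Phi_N(t)\,d\nu_{\Theta(t)+h/\sqrt N}.\]
This is holomorphic in $h$ on any fixed ball of $L^\infty$, for large $N$. On each site, the density of the perturbed law is $1+N^{-1/2}h_x\omega_x$ plus a centered term of norm $O(1/N)$. By independence, the product of these densities differs from $\prod_x(1+N^{-1/2}h_x\omega_x)$ by $o(1)$ in $L^2$. Hence, uniformly on such balls,
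\begin{equation}\label{eq:U}
U_N(t,h)=\sum_{n\ge0}\frac1{n!}\int_{\T^n}C_{N,n}(t)\,h^{\otimes n}+o(1).
\end{equation}
By Cauchy's formula, the same holds for derivatives in bounded directions. The tensors $h^{\otimes n}$ span a dense set of symmetric functions. By Vitali's theorem, weak convergence of all the $C_{N,n}(t)$ is thus equivalent to convergence of $U_N(t,h)$ for all smooth real $h$.

\begin{lem}\label{lem:limit}
Assume that $C_{N,n}(t_*)$ converges weakly in $L^2$ for every $n$. Then, along a subsequence, $C_{N,n}(t)\rightharpoonup C_n(t)$ for all $n$ and all $t\in[0,t_*]$. The limit satisfies
\begin{gather}
\sup_{[0,t_*]}\|C_n\|_{L^2}^2+\int_0^{t_*}\|C_n\|_{H^1}^2\le C^{n+1}n!,\label{eq:class}\\
C_n(t)=P_{t,t_*}^{\otimes n}C_n(t_*)+\int_t^{t_*}P_{t,t'}^{\otimes n}\Tr_{t'}C_{n+2}(t')\,dt'.\label{eq:hier}
\end{gather}
\end{lem}

\begin{proof}
Extract weak-$*$ limits $C_n$ in $L^\infty(0,t_*;L^2)$. By \eqref{eq:grad} and \eqref{eq:energy}, they satisfy the $H^1$ bound away from the diagonals. Their traces on the two sides of each diagonal agree by symmetry, which gives \eqref{eq:class}.

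Fix $t$ and a smooth real $h_t$. Let $h_{t'}:=P_{t,t'}^*h_t$, which solves the linearized equation $\partial_{t'}h=\partial_u^2(Dh)$. Proposition~\ref{prop:key} then applies on $[t,t_*]$ to $T=\Theta+h/\sqrt N$. Split $\T$ into arcs $I_i$ of length $\e$. For $x\ne y$, the pair correlation with respect to $\nu_T$ is $N\partial_{h_x}\partial_{h_y}U_N$. Hence \eqref{eq:key} and \eqref{eq:trace} give
\[U_N(t,h_t)=U_N(t_*,h_{t_*})+\frac1{2\e^2}\int_t^{t_*}\sum_i\Big(\int_{I_i}\kappa\Big)\,d^2U_N(t',h_{t'})[1_{I_i},1_{I_{i+1}}]\,dt'+O(\e^{\frac12})+o(1).\]
We let $N\uparrow\infty$ using \eqref{eq:U}, and then $\e\downarrow0$ using \eqref{eq:class}. We find that $U_N(t,h_t)$ converges to
\[\sum_n\frac1{n!}\Big(\int_{\T^n}C_n(t_*)h_{t_*}^{\otimes n}+\int_t^{t_*}\!\!\int_{\T^n}\big(\Tr_{t'}C_{n+2}(t')\big)h_{t'}^{\otimes n}\,dt'\Big).\]
So $C_{N,n}(t)$ converges weakly to the right-hand side of \eqref{eq:hier}, for every $t$. By dominated convergence, this limit coincides with $C_n(t)$ for almost every $t$.
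\end{proof}

\subsection{Uniqueness for the limiting hierarchy}
As in \cite{DJ}, we use that each singular kernel in the Duhamel expansion is smoothed by the propagator and integrated in time.

\begin{prop}\label{prop:unique}
A symmetric solution of \eqref{eq:hier} in the class \eqref{eq:class} is determined by its final data. In particular, no extraction is needed in Lemma~\ref{lem:limit}.
\end{prop}

\begin{proof}
Let the final data vanish. By standard parabolic estimates, $P_{t,t'}$ is bounded on $L^2$ and has norm $O((t'-t)^{-1/2})$ from $L^2$ to $H^1$. The latter allows us to take traces under the integral in \eqref{eq:hier}. By interpolation, its norm from $L^2$ to $L^\infty$ is $O((t'-t)^{-1/4})$, and so is its Hilbert-Schmidt norm. The linear form $\Tr_tP_{t,t'}^{\otimes2}$ on $L^2(\T^2)$ is therefore given by a kernel $k_{t,t'}$ with $\|k_{t,t'}\|_{L^2}\lesssim(t'-t)^{-1/4}$. Iterating \eqref{eq:hier}, we find for all $\ell\ge1$,
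\[C_n(t)=\int_{t<t_1<\ldots<t_\ell<t'<t_*}P_{t,t'}^{\otimes n}\big\langle k_{t_1,t'}\otimes\ldots\otimes k_{t_\ell,t'},\Tr_{t'}C_{n+2\ell+2}(t')\big\rangle_{L^2(\T^{2\ell})}.\]
By \eqref{eq:class}, we deduce
\[\|C_n(t)\|_{L^2}\le C^{n+\ell+1}(t_*-t)^{\frac{3\ell}4}\frac{\sqrt{(n+2\ell+2)!}}{\ell!}.\]
As $(n+2\ell+2)!\le3^{n+2\ell+2}(n+2)!\,\ell!^2$, this tends to $0$ as $\ell\uparrow\infty$ whenever $t_*-t$ is below a threshold independent of $n$. Repeating the argument finitely many times covers $[0,t_*]$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}
Let $\nu_{\Theta(t_*)}(A_N)\to0$, and take $\Phi_N(t_*):=1_{A_N}$. By \eqref{eq:bessel}, all final dual correlations tend to $0$. Lemma~\ref{lem:limit} and Proposition~\ref{prop:unique} give $\int\Phi_N(0)\,d\nu_{\Theta_\circ}=C_{N,0}(0)\to0$. Since $0\le\Phi_N(0)\le1$, the same holds under any initial law contiguous to $\nu_{\Theta_\circ}$. That is, $\mathbb P[z^N(t_*)\in A_N]\to0$. The last assertion of the theorem follows from contiguity and Chebyshev's inequality under $\nu_{\Theta(t)}$.\qed

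\section{Probabilistic interpretation of the limiting hierarchy}

This section is devoted to the proof of Theorem~\ref{th:fluct}. Given $c\in\R$ and a real $\varphi\in C^\infty(\T)$, we say that bounded observables at time $t$ are \emph{of type $(c,\varphi)$} if, for all smooth real $h$,
\[U_N(t,h)\to c\,\exp\Big(i\int_\T h\varphi-\frac12\int_\T\chi(t)\varphi^2\Big).\]
By \eqref{eq:U}, this convergence extends to complex $h$ and to uniformly convergent sequences of arguments. The constant $1$ is of type $(1,0)$. Types are transformed according to two rules.

\step1{Backward evolution.}
If a bounded dual solution is of type $(c,\varphi)$ at time $t_*$, we claim that at time $t\le t_*$ it is of type
\[\Big(c\,\exp\Big(-\int_t^{t_*}\!\!\int_\T\chi D|\partial_u\varphi_{t'}|^2dt'\Big),\ \varphi_t\Big),\qquad\varphi_t:=P_{t,t_*}\varphi.\]
This type corresponds to $C_n(t)=C_0(t)(i\varphi_t)^{\otimes n}$, where
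\[C_0(t)=c\,\exp\Big(-\frac12\int_\T\chi(t)\varphi_t^2-\int_t^{t_*}\!\!\int_\T\chi D|\partial_u\varphi_{t'}|^2dt'\Big).\]
By the equation for $\varphi_t$ and by \eqref{eq:kappa2},
\[\frac{dC_0}{dt}=C_0\int_\T\Big(-\frac12\varphi_t^2\,\partial_t\chi+\frac12\chi D\,\partial_u^2(\varphi_t^2)\Big)=\frac{C_0}2\int_\T\kappa\varphi_t^2=-C_0\Tr_t\big((i\varphi_t)^{\otimes2}\big).\]
Hence $(C_n)_n$ solves \eqref{eq:hier} in the class \eqref{eq:class}, and the claim follows from Proposition~\ref{prop:unique}.

\step2{Multiplication.}
Multiplication by $e^{iY_t^N(\psi)}$ turns type $(c,\varphi)$ into type $(c,\varphi+\psi)$. Indeed, an exponential tilt of a Gamma law only changes its scale, so that
\[e^{iY_t^N(\psi)}\,\nu_{\Theta+h/\sqrt N}=Z_N\,\nu_{\Theta+h_N/\sqrt N},\qquad h_N=h+i\chi\psi+O(N^{-\frac12}).\]
By the central limit theorem, $Z_N\to\exp(i\int h\psi-\frac12\int\chi\psi^2)$. The new generating function is $Z_NU_N(t,h_N)$, which has the claimed limit.

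\step3{Conclusion.}
Let $t_1\le\ldots\le t_k$. Start from the constant $1$ at time $t_k$. Alternately multiply by $e^{iY^N_{t_l}(\varphi_l)}$ and evolve backward to the preceding observation time, until time $0$ is reached. All these observables are bounded by $1$. By the Markov property, $U_N(0,0)$ is the expectation of $\exp(i\sum_lY^N_{t_l}(\varphi_l))$. Set $\psi_t:=\sum_{l:\,t_l\ge t}P_{t,t_l}\varphi_l$. By Steps~1 and~2,
\[U_N(0,0)\to\exp\Big(-\frac12\int_\T\chi(0)\psi_0^2-\int_0^{t_k}\!\!\int_\T\chi D|\partial_u\psi_t|^2dt\Big).\]
By \eqref{eq:mild}, this is the expectation of $\exp(i\sum_lY_{t_l}(\varphi_l))$. L\'evy's theorem then gives the convergence in law.\qed

\end{document}
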